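\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\zz{{\mathbb{Z}}}
\def\rr{{\mathbb{R}}}
\def\ee{{\mathbb{E}}}
\def\hh{{\mathcal{H}}}
\def\xx{{\mathbf{x}}}
\def\aalpha{{\boldsymbol{\alpha}}}
\def\bbeta{{\boldsymbol{\beta}}}
\def\del{{\partial}}
\def\vol{{\operatorname{vol}}}
\def\tr{{\operatorname{tr}}}
\def\per{{\operatorname{per}}}
\def\fin{{\hfill \square}}

\begin{document}

\title[On the Floer generators and hyperbolic volume]
{On the Floer generators and hyperbolic volume of links and three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The rank of the knot Floer homology of an alternating knot is its determinant, which is at least exponential in the hyperbolic volume. In this paper, we show that at the chain level such growth is universal. Every Heegaard diagram for a nontrivial non-split link, or for a closed irreducible three-manifold, has at least $e^{\vol/78\pi}$ Floer generators. For hyperbolic manifolds with injectivity radius bounded below, it follows that the logarithm of the Ozsv\'ath--Szab\'o simultaneous trajectory number is comparable to the volume. The proof combines $L^2$-torsion with a randomized procedure for destabilizing Heegaard diagrams.
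\end{abstract}

\maketitle

\section{Introduction}

The Heegaard Floer invariants of three-manifolds and links are the homology groups of complexes built from a Heegaard diagram $\hh=(\Sigma,\aalpha,\bbeta)$. If $\aalpha$ and $\bbeta$ consist of $n$ curves each, a {\em generator} is a set of $n$ intersection points, one on each alpha curve and one on each beta curve. We write $N(\hh)$ for the number of generators. Our purpose is to relate this number to hyperbolic geometry.

The motivation comes from alternating and quasi-alternating knots. Manolescu and Ozsv\'ath \cite{MO} proved that quasi-alternating links are thin for both Khovanov homology and knot Floer homology. In particular, for a quasi-alternating knot $K$, reduced Khovanov homology and knot Floer homology have rank $\det(K)$. For alternating knots more is true: there is a diagram whose generators all lie in one $\delta$-grading \cite{OSalt}, so that $N(\hh)=\det(K)$.

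For alternating knots this number also has a geometric meaning. Dunfield \cite{D} observed a nearly linear relation between $\log\det(K)$ and the volume, and Khovanov \cite{K} suggested a similar relation for the rank of his homology. Stoimenow \cite{St} proved that $\vol(S^3-K)\le C\log\det(K)$ for alternating knots. Champanerkar, Kofman and Purcell \cite{CKP} proposed $C=2\pi$, and showed that no smaller constant is possible. These results rest on the planar combinatorics of an alternating projection.

For a closed manifold $Y$, let $M(Y)$ be the minimum of $N(\hh)$ over all Heegaard diagrams of $Y$. This is the {\em simultaneous trajectory number}, introduced for rational homology spheres in \cite{OSprop}. Greene and Levine \cite{GL} proved that it is finite-to-one on rational homology spheres. In another direction, Cooper \cite{C} bounded the volume linearly by the length of any presentation of the fundamental group, hence by the total number of intersection points in a diagram. For fibered knots, Baldwin, Hanselman and Sivek \cite{BHS} bound the volume using the genus and the knot Floer homology of cyclic branched covers. As far as we know, no bound on the volume that is logarithmic in $N(\hh)$ was available for arbitrary diagrams.

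Throughout, three-manifolds are connected and oriented, and logarithms are natural unless a base is shown. If $X$ is compact and irreducible, with empty or toroidal boundary, $\vol(X)$ denotes the total volume of the hyperbolic pieces in its geometric decomposition. We prove the following:

\begin{theorem}
\label{links}
Let $L\subset S^3$ be a non-split link other than the unknot. Every Heegaard diagram $\hh$ for $L$, with any number of basepoints, satisfies
$$\vol(S^3-L)\le 78\pi\log N(\hh).$$
\end{theorem}

\begin{theorem}
\label{closed}
Every closed, irreducible three-manifold $Y$ satisfies
$$\vol(Y)\le 78\pi\log M(Y).$$
\end{theorem}

No assumption is made on the genus of the diagram, and the diagram need not be admissible. By the examples of \cite{CKP}, the best constant in Theorem~\ref{links} lies between $2\pi$ and $78\pi$.

The logarithm also gives the right order of growth for closed manifolds, apart from the effect of short geodesics. To remove this effect, let $M'(Y)\le M(Y)$ be the least number of generators when we also allow sutured diagrams for the exteriors of links in $Y$. Here the exterior is required to be an annular sutured manifold, in the sense of Section~\ref{sec:diagrams}.

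\begin{theorem}
\label{twosided}
There is a constant $C$, and for each $\epsilon>0$ a constant $C_\epsilon$, with the following properties. Every closed hyperbolic three-manifold $Y$ satisfies
$$\frac{\vol(Y)}{78\pi}\le \log M'(Y)\le C\,\vol(Y).$$
If the injectivity radius of $Y$ is at least $\epsilon$, then also
$$\frac{\vol(Y)}{78\pi}\le \log M(Y)\le C_\epsilon\,\vol(Y).$$
\end{theorem}

Recall from \cite{LeLe} that a rational homology sphere $Y$ is a {\em strong L-space} if $M(Y)=|H_1(Y;\zz)|$. Greene and Levine \cite{GL} asked whether every such manifold is the branched double cover of an alternating link. Independently of the answer, the inequality of Dunfield and Stoimenow extends to strong L-spaces, and to all knots that are thin at the chain level.

\begin{corollary}
\label{strong}
(a) An irreducible strong L-space $Y$ has Heegaard genus at most $\log_2|H_1(Y;\zz)|$, and $\vol(Y)\le 78\pi\log|H_1(Y;\zz)|$.

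(b) Suppose that a knot $K\subset S^3$ has a doubly pointed diagram whose generators all have the same $\delta$-grading. Then $K$ has tunnel number at most $\log_2\det(K)$, and $\vol(S^3-K)\le 78\pi\log\det(K)$.
\end{corollary}

We should be clear about what is not proved here. Our theorems concern the chain complex, and say nothing about the rank of its homology. The two can be far apart: Greene and Watson \cite{GW} found infinitely many L-spaces with first homology of order $25$, and $M$ is unbounded on these by \cite{GL}. For branched double covers of quasi-alternating links, any bound on $M$ in terms of the determinant would give finitely many such covers for each determinant, as predicted by Greene's conjecture \cite{G}. We have not been able to prove such a bound, and we do not settle that conjecture.

The proof starts from the theorem of L\"uck and Schick \cite{LS}, which expresses the volume as the logarithm of a Fuglede--Kadison determinant. The relevant matrix is a noncommutative version of the intersection matrix of $\hh$, whose permanent is $N(\hh)$. Estimating such a determinant by the norms of its entries is a familiar idea; cf. \cite[Section 3.7]{Lu}. Applied directly, it loses a constant factor for every curve in the diagram, and the number of curves may be far larger than $\log N(\hh)$. We therefore destabilize first. Section~\ref{sec:destab} shows that one can reach a diagram with at most $\log_2N(\hh)$ alpha curves. However, destabilization creates new intersection points, and these have to be controlled. This is the main step, carried out in Section~\ref{sec:paths}: we keep some additional curves, chosen at random with probabilities derived from the permanent inequality of Schrijver and Gurvits. The theorems are deduced in Section~\ref{sec:volume}.

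\section{Destabilizing a Heegaard diagram}
\label{sec:destab}

\subsection{Diagrams}
\label{sec:diagrams}

By a {\em diagram} we mean either a Heegaard diagram of a closed three-manifold, or a balanced sutured diagram in the sense of Juh\'asz \cite{J}. We write $\aalpha=(\alpha_1,\dots,\alpha_n)$ and $\bbeta=(\beta_1,\dots,\beta_n)$, and assume that all intersections are transverse. In the sutured case, the manifold $(X,\gamma)$ is obtained from $R_-(\gamma)\times[0,1]$ by attaching one-handles with belt circles $\alpha_i$, followed by two-handles along the curves $\beta_j$.

We call a balanced sutured manifold $(X,\gamma)$ {\em annular} if $X$ is irreducible, $\del X$ is a nonempty union of incompressible tori, and the sutures are essential curves on these tori. Then $R_-(\gamma)$ is a union of $\pi_1$-injective annuli.

Removing small disks around the basepoints of a Heegaard diagram for a link gives a sutured diagram for its exterior, with meridional sutures and with the same generators. For a non-split link in $S^3$ other than the unknot, this sutured manifold is annular.

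\subsection{The directed graph of a generator}

Let $\xx=\{x_1,\dots,x_n\}$ be a generator of $\hh$, and number the curves so that $x_v\in\alpha_v\cap\beta_v$. We define a directed graph $D=D(\hh,\xx)$ with vertex set $V=\{1,\dots,n\}$. It has one arc from $i$ to $j$ for every point of $\alpha_i\cap\beta_j$ that does not belong to $\xx$. Loops and parallel arcs are allowed. An arc $a$ runs from its tail $a^-$ to its head $a^+$.

Given a directed cycle in $D$, we obtain a new generator by exchanging the points $x_v$ at its vertices for the points corresponding to its arcs. We say that $S\subset V$ {\em cuts} $D$ if it meets every directed cycle, including every loop.

The following lemma is a standard halving argument. In matching theory it is a bound on the forcing number of \cite{HKZ}.

\begin{lemma}
\label{halving}
If $N=N(\hh)\ge1$, then there is a generator $\xx$ such that $D(\hh,\xx)$ is cut by a set $S_0$ with $|S_0|\le\log_2N$.
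\end{lemma}

\noindent\textbf{Proof.} If there are at least two generators, then some alpha curve carries two different points that occur in generators. One of these points occurs in at most half of the generators. Select it, and discard the generators that do not contain it. Repeat with the remaining generators. After at most $\log_2N$ steps a single generator $\xx$ is left, and it is the only one containing all the selected points. Let $S_0$ be the set of indices of these points. A directed cycle avoiding $S_0$ would give a second generator containing them. $\fin$

\subsection{Destabilization}

Suppose that $S$ cuts $D$. For $s,t\in S$, let $P_{st}$ be the number of directed walks of positive length from $s$ to $t$ whose interior vertices lie outside $S$. This number is finite, because such a walk cannot repeat an interior vertex.

\begin{lemma}
\label{destab}
If $S$ cuts $D(\hh,\xx)$, then there is a diagram $\hh_S$ for the same manifold, with curves $\alpha'_s,\beta'_s$ indexed by $s\in S$, such that
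$$|\alpha'_s\cap\beta'_t|=\begin{cases}1+P_{ss}&\text{if } s=t,\\ P_{st}&\text{otherwise.}\end{cases}$$
The genus of its Heegaard surface is that of $\Sigma$ minus $n-|S|$.
\end{lemma}

\noindent\textbf{Proof.} Take $v\notin S$. There is no loop at $v$, so $\alpha_v\cap\beta_v=\{x_v\}$. We remove each point of $\alpha_i\cap\beta_v$ with $i\ne v$ by sliding $\alpha_i$ over $\alpha_v$ along an arc of $\beta_v$, starting with the points closest to $x_v$. For $j\ne v$, each slide creates $|\alpha_v\cap\beta_j|$ new points in $\alpha_i\cap\beta_j$.

Now $\beta_v$ meets no alpha curve except $\alpha_v$. Hence we can remove the points of $\alpha_v\cap\beta_j$, $j\ne v$, by sliding $\beta_j$ over $\beta_v$, without creating any intersections. We then destabilize along $\alpha_v$ and $\beta_v$.

The effect on $D$ is to delete $v$, and to add an arc from $i$ to $j$ for each pair of arcs $i\to v\to j$. The set $S$ still cuts the new graph, so we can repeat the procedure until only $S$ remains. At that point the arcs correspond to the walks counted by the numbers $P_{st}$. $\fin$

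\begin{proposition}
\label{genus}
If a closed manifold has a Heegaard diagram with $N\ge1$ generators, then its Heegaard genus is at most $\log_2N$. If a knot has a doubly pointed diagram with $N\ge 1$ generators, then its tunnel number is at most $\log_2N$.
\end{proposition}

\noindent\textbf{Proof.} In both cases $\Sigma$ has genus $n$. By Lemmas~\ref{halving} and \ref{destab}, there is a diagram of the same kind with genus at most $\log_2N$. A knot with a doubly pointed diagram of genus $g$ is in one-bridge position with respect to the Heegaard surface, so its tunnel number is at most $g$. $\fin$
\medskip

Connected sums of copies of $\mathbb{RP}^3$ show that the first bound is sharp.

\section{Counting walks}
\label{sec:paths}

Throughout this section we fix a diagram $\hh$ with $N=N(\hh)\ge1$, together with a generator $\xx$ and a set $S_0$ as in Lemma~\ref{halving}. We write $D=D(\hh,\xx)$.

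The set $S_0$ is small, but we have no useful bound on the intersection numbers of $\hh_{S_0}$. The reason is that a generator of $\hh$ corresponds to a family of disjoint cycles in $D$, whereas a generator of $\hh_{S_0}$ may use walks that run into each other. Our goal is to repair this by enlarging $S_0$.

\begin{proposition}
\label{main}
There are a set $S$ with $S_0\subset S\subset V$, and a function $\varphi:V\to\rr$, such that
$$\prod_{s\in S}\Bigl(1+\sum_{t\in S}P_{st}\,e^{\varphi(t)-\varphi(s)}\Bigr)\le N^{13}.$$
\end{proposition}

If $N=1$ we can take $S=S_0=\emptyset$, so from now on we assume $N\ge2$.

\subsection{The Schrijver--Gurvits inequality}

For $0\le p\le1$, set
$$\eta(p)=-(1-p)\log(1-p)=p-\sum_{k\ge2}\frac{p^k}{k(k-1)}.$$
We use the convention $0\log0=0$. The following theorem was deduced by Gurvits \cite{Gu}, \cite{GS} from an inequality of Schrijver \cite{Sch}.

\begin{theorem}[Schrijver, Gurvits]
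\label{bethe}
Let $B=(b_{ij})$ be a square matrix with nonnegative entries, and let $(p_{ij})$ be a doubly stochastic matrix with $p_{ij}=0$ whenever $b_{ij}=0$. Then
$$\log\per(B)\ge\sum_{b_{ij}>0}\Bigl(p_{ij}\log\frac{b_{ij}}{p_{ij}}-\eta(p_{ij})\Bigr).$$
\end{theorem}

We apply this with $b_{ij}=|\alpha_i\cap\beta_j|$, so that $\per(B)=N$. Suppose that every intersection point $z$ of $\hh$ is given a weight $p_z\ge0$, and that the weights add up to $1$ along each curve. Let $p_{ij}$ be the total weight of $\alpha_i\cap\beta_j$. Concavity of the logarithm, and subadditivity of the concave function $\eta$, give
$$-\sum_{z\in\alpha_i\cap\beta_j}p_z\log p_z\le p_{ij}\log\frac{b_{ij}}{p_{ij}},\qquad \sum_{z\in\alpha_i\cap\beta_j}\eta(p_z)\ge\eta(p_{ij}).$$
Therefore
\begin{equation}
\label{points}
\log N\ge\sum_z\bigl(-p_z\log p_z-\eta(p_z)\bigr).
\end{equation}

\subsection{Circulations}

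Let $f$ be a nonnegative function on the arcs of $D$. For $v\in V$, write $\tau_v=\sum_{a^-=v}f_a$. When $\tau_v>0$, let
$$h_v=-\sum_{a^-=v}\frac{f_a}{\tau_v}\log\frac{f_a}{\tau_v}$$
be the entropy of the distribution of $f$ among the arcs leaving $v$. When $\tau_v=0$, let $h_v=0$. We set
$$E(f)=\sum_v\tau_vh_v.$$
This is a continuous, concave function of $f$.

Denote by $\mathcal F$ the compact convex set of all $f$ with $\tau_v\le1$ for every $v$. We call $f$ a {\em circulation} if $\sum_{a^+=v}f_a=\tau_v$ for every $v$.

\begin{lemma}
\label{circulation}
Every circulation $f\in\mathcal F$ satisfies $(1-\log2)\,E(f)\le\log N$.
\end{lemma}

\noindent\textbf{Proof.} Put $u_v=\tau_v/2$. Give the point $x_v$ the weight $1-u_v$, and the point corresponding to an arc $a$ the weight $f_a/2$. Because $f$ is a circulation, the weights add up to $1$ along each curve. The point $x_v$ contributes $\eta(u_v)+u_v\log u_v$ to the right-hand side of \eqref{points}. Grouping it with the arcs that leave $v$, we obtain
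\begin{equation}
\label{grouped}
\log N\ge\sum_v\Bigl(u_vh_v+\eta(u_v)-\sum_{a^-=v}\eta(f_a/2)\Bigr).
\end{equation}

Fix $v$ with $\tau_v>0$, and write $r_a=f_a/\tau_v$ for the arcs leaving $v$. Since $1-r^{k-1}\le-(k-1)\log r$ for $0<r\le1$, we have
$$1-\sum_ar_a^k=\sum_ar_a(1-r_a^{k-1})\le(k-1)h_v.$$
The power series for $\eta$ then gives
\begin{align*}
\sum_{a^-=v}\eta(f_a/2)-\eta(u_v)&=\sum_{k\ge2}\frac{u_v^k}{k(k-1)}\Bigl(1-\sum_ar_a^k\Bigr)\\
&\le h_v\sum_{k\ge2}\frac{u_v^k}{k}=h_v\bigl(-\log(1-u_v)-u_v\bigr).
\end{align*}
Hence the term of \eqref{grouped} at $v$ is at least $h_v\psi(u_v)$, where $\psi(u)=2u+\log(1-u)$. The function $\psi$ is concave and vanishes at $0$. As $\tau_v\le1$, it follows that
$$\psi(\tau_v/2)\ge\tau_v\,\psi(1/2)=(1-\log2)\,\tau_v.$$
Summing over $v$ proves the lemma. $\fin$
\medskip

The next lemma is the dual form of this estimate.

\begin{lemma}
\label{potential}
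There are a function $\varphi:V\to\rr$ and numbers $y_v\ge0$ such that
$$\sum_vy_v\le\frac{10}{3}\log N\qquad\text{and}\qquad\sum_{a^-=v}e^{\varphi(a^+)-\varphi(v)}\le e^{y_v}\ \text{ for all } v.$$
\end{lemma}

\noindent\textbf{Proof.} For $f\in\mathcal F$ and $\varphi\in\rr^V$, consider
$$\Lambda(f,\varphi)=E(f)+\sum_af_a\bigl(\varphi(a^+)-\varphi(a^-)\bigr).$$
For fixed $\varphi$, the maximum over $f$ can be taken separately at each vertex. Recall that the maximum of $\sum r_a(c_a-\log r_a)$ over probability vectors $(r_a)$ is $\log\sum e^{c_a}$. Thus $\max_f\Lambda(f,\varphi)=\sum_vy_v(\varphi)$, where
$$y_v(\varphi)=\log\max\Bigl\{1,\ \sum_{a^-=v}e^{\varphi(a^+)-\varphi(v)}\Bigr\}.$$

For fixed $f$, the infimum of $\Lambda$ over $\varphi$ is $E(f)$ if $f$ is a circulation, and $-\infty$ otherwise. The function $\Lambda$ is continuous, concave in $f$ and affine in $\varphi$, and $\mathcal F$ is compact and convex. By the minimax theorem and Lemma~\ref{circulation},
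$$\inf_\varphi\sum_vy_v(\varphi)=\max\{E(f)\mid f\in\mathcal F\text{ is a circulation}\}\le\frac{\log N}{1-\log2}.$$
Since $(1-\log2)^{-1}<10/3$ and $N\ge2$, a suitable $\varphi$ exists. $\fin$

\subsection{A random set of curves}

Fix $\varphi$ and $y_v$ as in Lemma~\ref{potential}, and give each arc the weight
$$q_a=\exp\bigl(\varphi(a^+)-\varphi(a^-)-y_{a^-}\bigr).$$
The weights of the arcs leaving any vertex add up to at most $1$, so they are the transition probabilities of a random walk that may die. For a walk $\omega$ with vertices $v_0,\dots,v_k$, let $q(\omega)$ be the product of the weights of its arcs. Then
\begin{equation}
\label{telescope}
e^{\varphi(v_k)-\varphi(v_0)}=q(\omega)\,e^{y_{v_0}+\dots+y_{v_{k-1}}}.
\end{equation}

We choose $S$ at random, including each vertex $v$ independently with probability
$$\rho_v=\begin{cases}1&\text{if } v\in S_0,\\ 1-e^{-2y_v}&\text{otherwise.}\end{cases}$$
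Since $S$ contains $S_0$, it cuts $D$. For $s\in S$, put
$$R_s=\sum_{t\in S}P_{st}\,e^{\varphi(t)-\varphi(s)}.$$

\begin{lemma}
\label{expectation}
If $\rho_s>0$, then $\ee[R_s\mid s\in S]\le2e^{y_s}$.
\end{lemma}

\noindent\textbf{Proof.} Let $S_1=S_0\cup\{s\}$. Let $\Omega$ be the set of directed walks of positive length that start at $s$ and have no interior vertex in $S_1$. Take $\omega\in\Omega$, with vertices $s=v_0,v_1,\dots,v_k$. Because $S_0$ cuts $D$, the vertices $v_1,\dots,v_k$ are distinct.

The walk $\omega$ contributes to $R_s$ exactly when $v_1,\dots,v_{k-1}\notin S$ and $v_k\in S$. Given that $s\in S$, this happens with probability
$$e^{-2y_{v_1}}\cdots e^{-2y_{v_{k-1}}}\,\rho'_{v_k},$$
where $\rho'_v=1$ for $v\in S_1$ and $\rho'_v=\rho_v$ otherwise.

Set $\sigma_v=1$ for $v\in S_1$, and $\sigma_v=1-e^{-y_v}$ otherwise. Then $\rho'_v\le2\sigma_v$ for every $v$. Using \eqref{telescope}, we get
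$$\ee[R_s\mid s\in S]\le2e^{y_s}\sum_{\omega\in\Omega}q(\omega)\,(1-\sigma_{v_1})\cdots(1-\sigma_{v_{k-1}})\,\sigma_{v_k}.$$
Start the random walk at $s$, and stop it with probability $\sigma_v$ whenever it arrives at a vertex $v$. The last sum is the probability that the walk stops before it dies, so it is at most $1$. $\fin$
\medskip

\noindent\textbf{Proof of Proposition~\ref{main}.} By Lemma~\ref{expectation} and Jensen's inequality,
$$\ee\bigl[\log(1+R_s)\mid s\in S\bigr]\le\log(1+2e^{y_s})\le\log3+y_s.$$
We have $\rho_s\le1$ for all $s$, and $\rho_s\le2y_s$ for $s\notin S_0$. Therefore
\begin{align*}
\ee\Bigl[\,\sum_{s\in S}\log(1+R_s)\Bigr]&\le\sum_{s\in V}\rho_s(\log3+y_s)\\
&\le\Bigl(|S_0|+2\sum_sy_s\Bigr)\log3+\sum_sy_s\\
&\le\Bigl(\Bigl(\frac1{\log2}+\frac{20}3\Bigr)\log3+\frac{10}3\Bigr)\log N.
\end{align*}
The last coefficient is less than $12.3$. Some choice of $S$ gives a value no larger than the expectation, and this choice proves the proposition. $\fin$

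\section{The volume bounds}
\label{sec:volume}

\subsection{$L^2$-torsion}

We refer to \cite{Lu} for background. Let $G$ be a group. A square matrix $A$ over $\rr[G]$, of size $n$, acts on $\ell^2(G)^n$. We write $\tr$ for the von Neumann trace, normalized so that the identity has trace $n$. When $A$ is injective, its Fuglede--Kadison determinant is given by
$$\log{\det}_G(A)=\tfrac12\,\tr\log(A^*A).$$
This determinant is multiplicative. On invertible real matrices it is the absolute value of the usual determinant.

We need the following theorem. The vanishing of the $L^2$-Betti numbers is due to Lott and L\"uck \cite{LL}, and the formula to L\"uck and Schick \cite{LS}. Their hypothesis on geometric decompositions holds by the geometrization theorem. See also \cite[Theorems 4.1 and 4.3]{Lu}.

\begin{theorem}[Lott--L\"uck, L\"uck--Schick]
\label{torsion}
Let $X$ be a compact, irreducible three-manifold whose boundary is a nonempty union of incompressible tori. Then the universal cover $\widetilde X$ is $L^2$-acyclic and of determinant class, and its $L^2$-torsion is $\rho^{(2)}(\widetilde X)=-\vol(X)/6\pi$.
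\end{theorem}

Let $\hh$ be a diagram for an annular sutured manifold $(X,\gamma)$, and let $G=\pi_1(X)$. Write $\widetilde R$ for the preimage of $R_-(\gamma)$ in $\widetilde X$. The handle decomposition given by $\hh$ presents the chain complex of $(\widetilde X,\widetilde R)$ as a single map
$$A:\zz[G]^n\longrightarrow\zz[G]^n$$
from degree two to degree one. The entry $A_{ij}$ associated to $\alpha_i$ and $\beta_j$ is a signed sum of group elements, one for each point of $\alpha_i\cap\beta_j$. Hence its operator norm satisfies
\begin{equation}
\label{norm}
\|A_{ij}\|\le|\alpha_i\cap\beta_j|.
\end{equation}

\begin{lemma}
\label{hadamard}
We have $N(\hh)\ge1$. Furthermore, for any positive numbers $c_1,\dots,c_n$,
$$\vol(X)\le6\pi\sum_{i=1}^n\log\Bigl(\sum_{j=1}^n|\alpha_i\cap\beta_j|\,\frac{c_j}{c_i}\Bigr).$$
\end{lemma}

\noindent\textbf{Proof.} Each component of $R_-(\gamma)$ collapses to a circle whose fundamental group injects into $G$. Thus $\widetilde R$ is $L^2$-acyclic and has vanishing $L^2$-torsion. By Theorem~\ref{torsion} and the additivity of torsion \cite[Theorem 3.35]{Lu}, the operator $A$ is injective with dense image, and
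$$\log{\det}_G(A)=\frac{\vol(X)}{6\pi}.$$

If there were no generator, Hall's theorem would give $k$ beta curves that together meet fewer than $k$ alpha curves. Then $A$ would inject $\ell^2(G)^k$ into $\ell^2(G)^{k-1}$, which is impossible by comparing von Neumann dimensions. So $N(\hh)\ge1$.

Now put $m_i=\sum_j|\alpha_i\cap\beta_j|\,c_j/c_i$, and define $A'_{ij}=A_{ij}\,c_j/(c_im_i)$. Then ${\det}_G(A)={\det}_G(A')\prod_im_i$. By \eqref{norm}, we have $\sum_j\|A'_{ij}\|\le1$ for each $i$, and hence
$$\tr(A'^*A')\le\sum_{i,j}\|A'_{ij}\|^2\le n.$$
Since $\log x\le x-1$, it follows that
$$\log{\det}_G(A')\le\tfrac12\bigl(\tr(A'^*A')-n\bigr)\le0.$$
This gives the desired inequality. $\fin$

\subsection{Lower bounds on the number of generators}

\begin{theorem}
\label{sutured}
Every diagram $\hh$ for an annular sutured manifold $(X,\gamma)$ satisfies $\vol(X)\le78\pi\log N(\hh)$.
\end{theorem}

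\noindent\textbf{Proof.} By Lemma~\ref{hadamard}, $\hh$ has a generator. Choose $\xx$ and $S_0$ as in Lemma~\ref{halving}, and then $S$ and $\varphi$ as in Proposition~\ref{main}. We apply Lemma~\ref{hadamard} to the diagram $\hh_S$ of Lemma~\ref{destab}, with $c_s=e^{\varphi(s)}$. The result is
$$\vol(X)\le6\pi\sum_{s\in S}\log\Bigl(1+\sum_{t\in S}P_{st}\,e^{\varphi(t)-\varphi(s)}\Bigr)\le6\pi\cdot13\log N(\hh),$$
as required. $\fin$
\medskip

\noindent\textbf{Proof of Theorem~\ref{links}.} Apply Theorem~\ref{sutured} to the exterior of $L$ with meridional sutures; see Section~\ref{sec:diagrams}. $\fin$
\medskip

For closed manifolds we use one more standard fact. If an irreducible manifold $Y$ is a Dehn filling of an irreducible manifold $X$ with toroidal boundary, then
\begin{equation}
\label{filling}
\vol(Y)\le\vol(X).
\end{equation}
Indeed, $\vol$ is a fixed multiple of the simplicial volume, which does not increase under Dehn filling \cite[Section 6.5]{T}, \cite{So}.
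\medskip

\noindent\textbf{Proof of Theorem~\ref{closed}.} Let $\hh$ be a Heegaard diagram for $Y$. If $\pi_1(Y)$ is finite, then $\vol(Y)=0$ and $N(\hh)\ge|H_1(Y;\zz)|\ge1$, so there is nothing to prove.

Suppose that $\pi_1(Y)$ is infinite. It is generated by loops dual to the alpha curves, so the loop dual to some $\alpha_j$ is nontrivial. Place two basepoints at the ends of a short arc that crosses $\alpha_j$ once and misses all the other curves. The resulting doubly pointed diagram describes a knot $K\subset Y$ freely homotopic to that loop.

In particular, $K$ does not lie in a ball, so its exterior $X$ is irreducible. Moreover, $X$ is not a solid torus, because $Y$ is irreducible with infinite fundamental group. Hence $\del X$ is incompressible, and $X$ with two meridional sutures is annular. Its diagram has the same generators as $\hh$. The conclusion follows from \eqref{filling} and Theorem~\ref{sutured}. $\fin$
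\medskip

\noindent\textbf{Proof of Corollary~\ref{strong}.} Part (a) follows from Proposition~\ref{genus} and Theorem~\ref{closed}. For part (b), the graded Euler characteristic of the knot Floer complex is the Alexander polynomial. Evaluating at $-1$, we find that the generators, counted with the signs $(-1)^\delta$, add up to $\pm\det(K)$. Under our hypothesis this means that $N(\hh)=\det(K)$. The claim is trivial for the unknot, and otherwise it follows from Proposition~\ref{genus} and Theorem~\ref{links}. $\fin$

\subsection{Upper bounds on the number of generators}

It remains to construct small diagrams. We use the theorem of J{\o}rgensen and Thurston \cite[Section 5.11]{T}, of which a detailed proof appears in \cite{KR}. For every sufficiently small $\epsilon>0$, it provides a constant $K_\epsilon$ such that the $\epsilon$-thick part of any closed hyperbolic manifold $Y$ can be triangulated with at most $K_\epsilon\vol(Y)$ tetrahedra. The thick part is the exterior of a link of closed geodesics. If this link is nonempty, its exterior is irreducible and has incompressible boundary.
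\medskip

\noindent\textbf{Proof of Theorem~\ref{twosided}.} The lower bounds follow from Theorems~\ref{closed} and \ref{sutured}, together with \eqref{filling}.

For the upper bounds, let $X$ be the $\epsilon$-thick part of $Y$, triangulated with $T\le K_\epsilon\vol(Y)$ tetrahedra. After subdividing and enlarging $K_\epsilon$, we may assume that the triangulation is simplicial. It gives a handle decomposition with one handle for each simplex. There are at most $4T$ two-handles, and each passes over one-handles three times.

Suppose first that $X=Y$. We cancel all but one of the zero-handles along a spanning tree, and all but one of the three-handles along a dual spanning tree. This leaves a Heegaard diagram with at most $4T$ beta curves, each of which contains at most three intersection points. Hence $M(Y)\le3^{4T}$. This proves the second assertion, after decreasing $\epsilon$ if necessary so that the thick part is all of $Y$.

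If $X\ne Y$, choose on each boundary torus an essential simple closed curve in the one-skeleton. Let $R_-$ be a regular neighborhood of these curves in $\del X$. This makes $X$ an annular sutured manifold. The handles belonging to the chosen curves form $R_-\times[0,1]$. We cancel the other zero-handles along a forest rooted on these curves, and the three-handles along a dual forest rooted at boundary triangles. What remains is a sutured diagram, which is balanced because $\chi(X)=\chi(R_-)=0$. As before, it has at most $3^{4T}$ generators.

In either case $M'(Y)\le3^{4T}$. Fixing $\epsilon$ once and for all gives the first assertion. $\fin$

\begin{thebibliography}{99}

\bibitem{BHS} J. A. Baldwin, J. Hanselman and S. Sivek, {\em Ribbon concordance and fibered predecessors, II: the general case}, arXiv:2602.21109.

\bibitem{CKP} A. Champanerkar, I. Kofman and J. S. Purcell, {\em Geometrically and diagrammatically maximal knots}, J. London Math. Soc. 94 (2016), 883--908.

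\bibitem{C} D. Cooper, {\em The volume of a closed hyperbolic 3-manifold is bounded by $\pi$ times the length of any presentation of its fundamental group}, Proc. Amer. Math. Soc. 127 (1999), 941--942.

\bibitem{D} N. Dunfield, {\em An interesting relationship between the Jones polynomial and hyperbolic volume}, online note.

\bibitem{G} J. E. Greene, {\em Homologically thin, non-quasi-alternating links}, Math. Res. Lett. 17 (2010), 39--49.

\bibitem{GL} J. E. Greene and A. S. Levine, {\em Strong Heegaard diagrams and strong L-spaces}, Algebr. Geom. Topol. 16 (2016), 3167--3208.

\bibitem{GW} J. E. Greene and L. Watson, {\em Turaev torsion, definite 4-manifolds, and quasi-alternating knots}, Bull. London Math. Soc. 45 (2013), 962--972.

\bibitem{Gu} L. Gurvits, {\em Unleashing the power of Schrijver's permanental inequality with the help of the Bethe approximation}, arXiv:1106.2844.

\bibitem{GS} L. Gurvits and A. Samorodnitsky, {\em Bounds on the permanent and some applications}, Proc. 55th IEEE Symposium on Foundations of Computer Science (2014), 90--99.

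\bibitem{HKZ} F. Harary, D. J. Klein and T. P. \v{Z}ivkovi\'c, {\em Graphical properties of polyhexes: perfect matching vector and forcing}, J. Math. Chem. 6 (1991), 295--306.

\bibitem{J} A. Juh\'asz, {\em Holomorphic discs and sutured manifolds}, Algebr. Geom. Topol. 6 (2006), 1429--1457.

\bibitem{K} M. Khovanov, {\em Patterns in knot cohomology I}, Experiment. Math. 12 (2003), 365--374.

\bibitem{KR} T. Kobayashi and Y. Rieck, {\em A linear bound on the tetrahedral number of manifolds of bounded volume (after J{\o}rgensen and Thurston)}, Contemp. Math. 560 (2011), 27--42.

\bibitem{LeLe} A. S. Levine and S. Lewallen, {\em Strong L-spaces and left-orderability}, Math. Res. Lett. 19 (2012), 1237--1244.

\bibitem{LL} J. Lott and W. L\"uck, {\em $L^2$-topological invariants of 3-manifolds}, Invent. Math. 120 (1995), 15--60.

\bibitem{Lu} W. L\"uck, {\em $L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

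\bibitem{LS} W. L\"uck and T. Schick, {\em $L^2$-torsion of hyperbolic manifolds of finite volume}, Geom. Funct. Anal. 9 (1999), 518--567.

\bibitem{MO} C. Manolescu and P. Ozsv\'ath, {\em On the Khovanov and knot Floer homologies of quasi-alternating links}, Proceedings of G\"okova Geometry-Topology Conference 2007, 60--81.

\bibitem{OSalt} P. Ozsv\'ath and Z. Szab\'o, {\em Heegaard Floer homology and alternating knots}, Geom. Topol. 7 (2003), 225--254.

\bibitem{OSprop} P. Ozsv\'ath and Z. Szab\'o, {\em Holomorphic disks and three-manifold invariants: properties and applications}, Ann. of Math. 159 (2004), 1159--1245.

\bibitem{Sch} A. Schrijver, {\em Counting 1-factors in regular bipartite graphs}, J. Combin. Theory Ser. B 72 (1998), 122--135.

\bibitem{So} T. Soma, {\em The Gromov invariant of links}, Invent. Math. 64 (1981), 445--454.

\bibitem{St} A. Stoimenow, {\em Graphs, determinants of knots and hyperbolic volume}, Pacific J. Math. 232 (2007), 423--451.

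\bibitem{T} W. P. Thurston, {\em The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\end{thebibliography}

\end{document}
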